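\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Roman{main}}

\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\HH}{\mathcal H}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Ovoids of the $G_2(q)$ Hexagon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the quadric $Q(6,q)$, or equivalently the generalized hexagon
of type $G_2(q)$, has an ovoid only when $q$ is a power of $3$.
\end{abstract}

\maketitle

\section{Introduction}

A theorem of Thas \cite{Thas} says that a geometry of type $O(7,q)$ has no
ovoid when $q$ is even. On the other hand, ovoids exist whenever $q$ is a power
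of 3. They arise from the 2-transitive collineation groups $PGU(3,q)$ and, for
odd powers of 3, ${}^2G_2(q)$ (Kantor \cite{Kantor}, Thas \cite{Thas}). It has
long been conjectured that no other characteristic can occur
(cf.~\cite{OT,BGS}). Our purpose is to prove this conjecture, with no
hypothesis concerning groups.

An \emph{$m$-ovoid} of an orthogonal geometry is a set of singular points
having exactly $m$ members in each maximal totally singular subspace; when
$m=1$ it is an \emph{ovoid}. The singular points of an $O(7,q)$ geometry form
the quadric $Q(6,q)$. They are also the points of the generalized hexagon of
type $G_2(q)$ (the split Cayley hexagon), and an \emph{ovoid} of this hexagon
is a set of $q^3+1$ pairwise opposite points. We will prove three theorems.

\begin{main}
A geometry of type $O(7,q)$ has an ovoid if and only if $q$ is a power of~$3$.
\end{main}

\begin{main}
{\rm(i)} The generalized hexagon of type $G_2(q)$ has an ovoid if and only if
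$q$ is a power of $3$.

{\rm(ii)} A geometry of type $O(2r+1,q)$, $r\ge2$, has an ovoid if and only if
either $r=2$, or $r=3$ and $q$ is a power of $3$.
\end{main}

\begin{main}
If $q$ is odd and $\OO$ is an $m$-ovoid of a geometry of type $O(7,q)$, then
$|\OO\cap H|\equiv m\pmod q$ for every hyperplane $H$.
\end{main}

Write $q=p^h$ with $p$ prime. What remained of Theorem I was the case $p>3$,
$h>1$. O'Keefe and Thas \cite{OT} showed that $O(7,q)$ has no ovoid if
$q\ne3$ is odd and all ovoids of $O(5,q)$ are elliptic quadrics. Ball, Govaerts
and Storme \cite{BGS} verified the latter hypothesis for prime $q$. However, it
is false for every odd $q$ that is not a prime \cite{Kantor}. The $p$-rank
bound of Blokhuis and Moorhouse \cite{BM} gives no contradiction for $O(7,q)$,
$q$ odd, and the two-graph argument of Gunawardena and Moorhouse \cite{GM}
starts with $O(9,q)$. For ovoids, the congruence in Theorem III was known
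modulo $p$ (\cite{BGS}, following Ball \cite{Ball}).

In their work on antiflag transitive groups, Cameron and Kantor \cite{CK}
were led to the $G_2(q)$ hexagon by the powers of $p$ dividing certain orbit
lengths. Here there is no group, and we use instead the powers of $p$ dividing
hyperplane intersection numbers. These are expanded in Teichm\"uller monomials,
as in Chandler, Sin and Xiang \cite{CSX}. The new step is (4.1), which plays the
equation of the quadric against the fact that only elliptic hyperplanes can have
unexpected intersection numbers, and does so separately for each of the $h$
digits in base $p$. The outcome is that the sums over an ovoid of a large class
of polynomials are all controlled by one nonzero form, of degree $p-3$ in each
digit. For $p=3$ this form is a constant. For $p>3$ it cannot exist.

Apart from the geometry of quadrics, the proofs for odd $q$ use only
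Stickelberger's congruence and, at one point, some standard representation
theory of algebraic groups. Neither the classification of finite simple groups
nor a computer is involved.

Sections 2--4 prove Theorem III. Section 5 produces the form just mentioned,
and Sections 6 and 7 complete the proof of Theorem I. Theorem II and some other
consequences are in Section 8.

\section{Preliminaries}

Until Section 8, $q=p^h$ is odd, and $K$ is an algebraic closure of $GF(q)$.
Dimensions are vector space dimensions. After scaling the quadratic form we may
assume that $V=GF(q)^7$, with
$$B(u,v)=\sum u_iv_i,\qquad Q(v)=\half B(v,v).$$
When a function that is unchanged by scalars is summed over a set of points,
each point is represented by any vector spanning it. A vector $\xi$ is
\emph{elliptic} if $\xi^\perp$ has type $O^-(6,q)$. There is a sign $\epsilon$
such that $\xi$ is elliptic exactly when $Q(\xi)^{(q-1)/2}=\epsilon$.

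\begin{lemma}
Let $\OO$ be an $m$-ovoid, and let $g(\xi)$ be the number of points of $\OO$ not
in $\xi^\perp$. Then $|\OO|=m(q^3+1)$, and $q^2\mid g(\xi)$ unless $\xi$ is
elliptic. If $m=1$ and $z\ne0$ is singular, then $|\OO\cap z^\perp|$ is $1$ or
$q^2+1$.
\end{lemma}

\begin{proof}
Count incidences between $\OO$ and the totally singular planes of $V$, or those
of $\xi^\perp$. This gives $|\OO|$, and shows that
$|\OO\cap\xi^\perp|=m(q^2+1)$ if $\xi^\perp$ has type $O^+(6,q)$ or if
$\langle\xi\rangle$ is a singular point not in $\OO$. If
$\langle\xi\rangle\in\OO$, the number is $m(q^2+1)-q^2$.
\end{proof}

For a polynomial $F$ on a nondegenerate orthogonal space, $F(\partial)$ is the
differential operator obtained by replacing each linear form $B(u,\cdot)$ by
differentiation in the direction $u$. Set $\Delta=Q(\partial)$; thus
$\Delta=\half\sum\partial_i^2$ on $V$. In dimension $n$, for a form $F$ of
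degree $d$,
\begin{equation}
\Delta(Q^bF)=Q^b\Delta F+b\,(b+d+\half n-1)\,Q^{b-1}F .
\end{equation}
Fractions such as $\half n$ are read in $K$.

Let $S=K[x_1,\dots,x_7]/(x_1^p,\dots,x_7^p)$, with homogeneous components $S_d$
(and $S_d=0$ for $d<0$). The next lemma is a standard calculation with Jordan
blocks (compare Han and Monsky \cite{HM}).

\begin{lemma}
{\rm(i)} If $d>5(p-1)$ then $S_d=QS_{d-2}$.

{\rm(ii)} If $d\le2(p-1)$ and $0<b<p$, then the kernel of multiplication by $Q^b$
on $S_d$ is $Q^{p-b}S_{d-2(p-b)}$.
\end{lemma}

\begin{proof}
A finite-dimensional graded module for $K[e]/(e^p)$, $\deg e=2$, is a direct sum
of cyclic graded modules, or \emph{strings}, unique up to isomorphism. The
\emph{center} of a string is the average of its lowest and highest degrees. Call
a module \emph{centered at $c$} if all of its strings of dimension less than $p$
have center $c$. Let $e$ act on tensor products as $e\otimes1+1\otimes e$. We
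claim that the tensor product of modules centered at $c$ and $c'$ is centered at
$c+c'$.

Let $J_l$ be the string of dimension $l$ and center 0. Then $J_p\otimes J_l$ is
free, since $K[X,Y]/(X^p,Y^l)$ is free over $K[X+Y]/((X+Y)^p)$. If $2\le l<p$
then $J_2\otimes J_l\cong J_{l+1}\oplus J_{l-1}$. (For, $K[X,Y]/(X^2,Y^l)$ has two
generators over $K[X+Y]$, in its two lowest degrees, and $(X+Y)^l\ne0$.) By
induction, $J_2^{\otimes r}$ is centered at 0, and has $J_{r+1}$ as a summand if
$r<p$. Hence $J_l\otimes J_{l'}$ is a summand of $J_2^{\otimes(l+l'-2)}$, and the
claim follows.

With $e=\half x^2$, the ring $K[x]/(x^p)$ consists of two strings with center
$\half(p-1)$. Thus $S$, with $e=Q$, is centered at $\frac72(p-1)$. A string of
dimension less than $p$ therefore begins in a degree $i$ with
$2(p-1)<i\le\frac72(p-1)$. A string of dimension $p$ begins in degree at most
$7(p-1)-2(p-1)$. Both assertions follow.
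\end{proof}

\emph{Notation.} Let $\PP=K[X_0,\dots,X_{h-1}]$, where
$X_j=(X_{j1},\dots,X_{j7})$ and $j$ is read mod $h$. For $F\in\PP$ and $\xi\in V$
write
$$F[\xi]=F(\xi,\xi^p,\dots,\xi^{p^{h-1}}),$$
powers of vectors being taken coordinatewise. We say that $F$ has
\emph{multidegree} $(d_j)$ if it is homogeneous of degree $d_j$ in $X_j$ for
each $j$. Let $Q_j$ and $\Delta_j$ be $Q$ and $\Delta$ in the variables $X_j$, and
put $Q^b=\prod Q_j^{b_j}$ for $b=(b_j)$.

Monomials are written $X^\alpha$, $\alpha=(\alpha_{ji})$, with
$|\alpha|=\sum\alpha_{ji}$ and $\alpha!=\prod\alpha_{ji}!$. Call $\alpha$
\emph{reduced} if all $\alpha_{ji}<p$. The reduced monomials yield a basis of the
space of functions $V\to K$. Replacing a factor $X_{ji}^p$ by $X_{j+1,i}$ does not
change the function, and lowers the degree by $p-1$.

A polynomial $A$ has \emph{order at most $r$} if it is annihilated by every
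product of $r+1$ of the operators $\Delta_j$, repetitions allowed. (For $r<0$
this means that $A=0$.) Finally, set $I(F)=\sum_{\xi\in V}F[\xi]$.

\begin{lemma}
{\rm(i)} $-I(F)$ is the sum of the coefficients in $F$ of the monomials
$\prod_jX_j^{pc_{j+1}-c_j}$, where $c=(c_{ji})$ runs over all arrays of positive
integers.

{\rm(ii)} Let $A$ and $W$ be homogeneous. Suppose that $A$ has order at most $r$,
and that $W=DW'$ with $D$ a product of $l$ of the $\Delta_j$. If
$$l>r+\frac{\deg A+\deg W}{p-1}-7h,$$
then $I(AW)=0$.
\end{lemma}

\begin{proof}
(i) $I(X^\alpha)$ is $(-1)^7$ if each of the seven numbers
$\sum_j\alpha_{ji}p^j$ is a positive multiple of $q-1$, and is 0 otherwise. The
equations $\alpha_{ji}=pc_{j+1,i}-c_{ji}$ have the unique rational solution
$c_{ji}=(q-1)^{-1}\sum_{n=0}^{h-1}\alpha_{j+n,i}\,p^n$. This consists of positive
integers precisely in the first case.

(ii) We may assume that $r\ge0$. Only arrays with $(p-1)|c|=\deg A+\deg W$
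matter in (i). For such an array, let $L$ extract the coefficient of
$\prod X_{ji}^{pc_{j+1,i}-1}$, and let $Y=\prod X_{ji}^{c_{ji}-1}$. The
coefficient in question is $L(YA\cdot DW')$. Since $L$ vanishes on all partial
derivatives, this equals $L(D(YA)\cdot W')$. Now
$$\Delta_j^n(X_{ji}F)=X_{ji}\Delta_j^nF+n\,\partial_{ji}\Delta_j^{n-1}F,$$
so multiplication by a variable raises the order by at most 1. Thus $YA$ has
order at most $r+|c|-7h<l$, and $D(YA)=0$.
\end{proof}

\section{Intersection numbers modulo powers of $p$}

In this section and the next, $\OO$ is an $m$-ovoid and $g$ is as in (2.1). Let
$R$ be the unramified extension of the $p$-adic integers with residue field
$GF(q)$, and $\tau\colon GF(q)\to R$ the Teichm\"uller map. Write
$\tau(\xi)^\alpha=\prod_{j,i}\tau(\xi_i)^{\alpha_{ji}p^j}$. For reduced $\alpha$
these form an $R$-basis of the functions $V\to R$.

Call $\alpha$ \emph{admissible} if $\alpha\ne0$ and $q-1$ divides
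$\sum\alpha_{ji}p^j$. In that case $\sigma(\alpha)=|\alpha|/(p-1)$ is an integer,
and we set
$$M(\alpha)=\sum_{s\in\OO}\tau(s)^\alpha .$$
If an admissible $\alpha$ is not reduced, then $M(\alpha)=M(\alpha')$ for a
reduced admissible $\alpha'$ with $\sigma(\alpha')<\sigma(\alpha)$.

\begin{lemma}
$g(\xi)=\sum c_\alpha M(\alpha)\tau(\xi)^\alpha$, summed over all reduced
admissible $\alpha$. Here $c_\alpha=p^{\sigma(\alpha)-h}u_\alpha$, where
$u_\alpha\in R$ and $u_\alpha\equiv(-1)^{\sigma(\alpha)}/\alpha!\pmod p$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a primitive $p$th root of 1 and $\pi=\zeta-1$, so that $\pi^{p-1}$
is $-p$ times a unit congruent to 1 mod $\pi$. Expand the additive character
$\psi(t)=\zeta^{{\rm Tr}\,t}$ of $GF(q)$ as $\sum_{n=0}^{q-1}\gamma_n\tau(t)^n$.
Then $\gamma_0=1$ and $\gamma_{q-1}=-q/(q-1)$, while the other $\gamma_n$ are
Gauss sums divided by $q-1$. Stickelberger's congruence \cite[\S11.2]{BEW} states
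that, if $n$ has digits $n_j$ in base $p$, then
$$\gamma_n\equiv\frac{\pi^{\sum n_j}}{\prod n_j!}\pmod{\pi^{1+\sum n_j}};$$
this also holds for $n=q-1$, by Wilson's theorem. Let $\gamma_\alpha$ be the
product of the seven numbers $\gamma_n$ with $n=\sum_j\alpha_{ji}p^j$. Then
$$1-\tau(B(s,\xi))^{q-1}=\frac1q\sum_{t\in GF(q)}\prod_i\psi(ts_i\xi_i)
=1+\frac{q-1}q\sum_\alpha\gamma_\alpha\tau(s)^\alpha\tau(\xi)^\alpha ,$$
with $\alpha$ reduced and admissible. Taking $s=(1,\dots,1)$ shows that
$c_\alpha=(1-q)\gamma_\alpha/q$ lies in $R$. Now sum over $s\in\OO$.
\end{proof}

Let $\nu$ be the largest integer $\le h$ such that $p^\nu$ divides all values of
$g$, and let $a(\xi)$ be $g(\xi)/p^\nu$ mod $p$. The function $a$ is unchanged by
nonzero scalars, and by (2.1) \emph{it vanishes except at elliptic vectors}. By
(3.1),
\begin{equation}
p^{\sigma(\alpha)-h-\nu}M(\alpha)\in R\qquad
\text{for every reduced admissible }\alpha .
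\end{equation}
Moreover, $a(\xi)=A[\xi]$ for $A=\sum a_\alpha X^\alpha$, where $\alpha$ is reduced
and admissible and $\alpha!\,a_\alpha$ is the residue of
$(-1)^{\sigma(\alpha)}p^{\sigma(\alpha)-h-\nu}M(\alpha)$. Let $A_\lambda$ be the
component of $A$ of multidegree $\lambda$.

\begin{lemma}
If $A_\lambda$ has degree $(p-1)\sigma$, then it has order at most
$\nu+h-\sigma$.
\end{lemma}

\begin{proof}
Let $D=\prod\Delta_j^{l_j}$ with $l=\sum l_j>\nu+h-\sigma$, and write
$\prod Q_j^{l_j}=\sum v_\gamma X^\gamma$ with $v_\gamma\in\mathbb Z[\half]$. If
$\beta$ is reduced and has the multidegree of $DA_\lambda$, then $\beta!$ times the
coefficient of $X^\beta$ in $DA_\lambda$ is the residue of
$$(-1)^\sigma p^{\sigma-h-\nu}\sum_\gamma v_\gamma M(\beta+\gamma),$$
the sum being over those $\gamma$ for which $\beta+\gamma$ is reduced. The other
$\gamma$ may be included, since by (3.2) their terms are divisible by $p$. The
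complete sum is
$$\sum_{s\in\OO}\tau(s)^\beta\prod_jQ\big(\tau(s)^{p^j}\big)^{l_j}.$$
Each $s$ is singular, so $p$ divides each $Q(\tau(s)^{p^j})$, and $p^l$ divides
the sum. Since $\sigma-h-\nu+l>0$, the residue is 0.
\end{proof}

For $W\in\PP$ set
$$\Lambda(W)=\sum_{\xi\in V}a(\xi)W[\xi]=\sum_\lambda I(A_\lambda W).$$
When (3.3) is inserted into (2.4ii), the number $\sigma$ cancels, and we obtain
the following.

\begin{corollary}
Let $W=DW'$ be homogeneous, where $D$ is a product of $l\ge0$ of the $\Delta_j$.
If $\,l+6h-(\deg W)/(p-1)>\nu$, then $\Lambda(W)=0$.
\end{corollary}

\section{The heart of the proof}

If $H$ has multidegree $(d_j)$, let $\delta(H)=\sum_{j=0}^{h-1}d_jp^j$. This is
the degree of $H[\xi]$ as a form in $\xi$.

\begin{proposition}
Let $H\in\PP$ have multidegree $(d_j)$. Assume that either $\nu<h$ or
$\delta(H)\le4(q-1)$. Then $\Lambda(Q^bH)=0$ for all $b$.
\end{proposition}

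\begin{proof}
We use induction on $\deg H$, for all $b$ simultaneously. Each polynomial to which
the inductive hypothesis is applied will have $\delta$ at most $\delta(H)$.

If some $d_j>5(p-1)$, then $H$ lies in the ideal $(Q_j,X_{j1}^p,\dots,X_{j7}^p)$,
by (2.3i). Absorb the factor $Q_j$ into $Q^b$, replace each $X_{ji}^p$ by
$X_{j+1,i}$, and apply induction. Thus, we may assume that $d_j\le5(p-1)$ for all
$j$.

We have $Q^b[\xi]=Q(\xi)^n$, where $n=\sum b_jp^j$. Since $a$ vanishes except
where $Q^{(q-1)/2}=\epsilon$, changing $n$ by $\half(q-1)$ only multiplies
$\Lambda(Q^bH)$ by $\epsilon$. We may therefore take $0\le n<\half(q-1)$, and let
$b_j$ and $b'_j$ be the digits of $n$ and of $n'=n+\half(q-1)$. \emph{It suffices
to show that one of $\Lambda(Q^bH)$, $\Lambda(Q^{b'}H)$ is $0$.} Since $a$ is
unchanged by scalars, we may also assume that $q-1$ divides $\delta(H)+2n$.

Define integers
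$$t_j=\frac1{q-1}\sum_{i=0}^{h-1}(d_{j+i}+2b_{j+i})\,p^i,\qquad
\text{so that}\qquad d_j+2b_j=pt_{j+1}-t_j,$$
and define $t'_j$ in the same way using $b'$. Neither $b$ nor $b'$ has all digits
equal to $p-1$, so $t_j,t'_j\le6$. If $\kappa_j\in\{0,1\}$ is the carry into the
$j$th digit when $\half(q-1)$ is added to $n$, then $\kappa_0=\kappa_h=0$ and
$b'_j-b_j=\half(p-1)+\kappa_j-p\kappa_{j+1}$. It follows that
$$t'_j-t_j=1-2\kappa_j=\pm1 .$$

Set $r_j=1$ if $(b_j+1)(b_j+d_j+\frac72)\ne0$ in $K$, and $r_j=0$ otherwise.
Define $r'_j$ similarly. Consider
$$W=\Big(\prod_j\Delta_j^{r_j}\Big)\Big(Q^bH\prod_jQ_j^{r_j}\Big).$$
By (2.2), $W$ is a nonzero multiple of $Q^bH$, plus terms $Q^{b''}H''$ in which
$H''$ is obtained from $H$ by applying at least one $\Delta_j$. By induction,
$\Lambda$ vanishes on these terms. Also, $\deg W=(p-1)\sum t_j$. Hence, by (3.4),
$\Lambda(Q^bH)=0$ if $\sum(6-t_j+r_j)>\nu$. The same holds for $b'$. We are
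reduced to proving that
$$\sum_jC_j>2\nu,\qquad\text{where}\quad C_j=(6-t_j)+(6-t'_j)+r_j+r'_j .$$

We claim that $C_j\ge2$ for every $j$. Clearly $C_j\ge3$ unless
$\{t_j,t'_j\}=\{5,6\}$. In that case we must show that $r_j$ and $r'_j$ are not
both 0. Suppose that they are. The remaining calculation takes place in $GF(p)$
and is symmetric in $b$ and $b'$, so let $t_j=5$ and $t'_j=6$. Then
$$d_j=-5-2b_j=-6-2b'_j,$$
whence $b_j-b'_j=\half$. Moreover, $r_j=0$ gives $b_j\in\{-1,-\frac32\}$, and
$r'_j=0$ gives $b'_j\in\{-1,-\frac52\}$. But then $b_j-b'_j$ is one of
$0,\frac32,-\half,1$, and none of these is $\half$. This proves the claim.

Thus $\sum C_j\ge2h$, which is enough if $\nu<h$. If $\delta(H)\le4(q-1)$, then
$t_0=(\delta(H)+2n)/(q-1)<5$. Then $C_0\ge3$, and $\sum C_j>2h\ge2\nu$.
\end{proof}

\emph{Proof of Theorem III.} If $\nu<h$, then $a\ne0$ by the choice of $\nu$,
whereas (4.1) shows that $a$ is orthogonal to every function on $V$. Thus
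$\nu=h$, and $|\OO\cap\xi^\perp|=|\OO|-g(\xi)\equiv m\pmod q$ for all $\xi$.

\section{A form of degree $p-3$}

From now on $\OO$ is an ovoid. We know that $\nu=h$. Set
$$k=\half(p-3).$$
If $F$ is a linear combination of admissible monomials, write
$\mu(F)=\sum_{s\in\OO}F[s]$. By (3.2),
\begin{equation}
\mu(X^\alpha)=0\qquad\text{if $\alpha$ is admissible and }\sigma(\alpha)<2h .
\end{equation}

\begin{proposition}
There is a nonzero $\Theta\in\PP$, of multidegree $(2k,\dots,2k)$, such that
$\Delta_j\Theta=0$ for all $j$ and
$$\mu(F)=F(\partial)\Big(\Theta\prod_jQ_j^{k+2}\Big)$$
for every $F$ of multidegree $(2p-2,\dots,2p-2)$.
\end{proposition}

\begin{proof}
Let $\Psi$ be the component of $A$ of multidegree $(2p-2,\dots,2p-2)$. Its
coefficients are $\mu(X^\alpha)/\alpha!$. Hence $\mu(F)=F(\partial)\Psi$ for all $F$
of that multidegree: for a monomial that is not reduced both sides are 0, by
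(5.1). If $t$ and $t'$ span distinct points of $\OO$, then
$$\sum_{s\in\OO}B(s,t)^{q-1}B(s,t')^{q-1}=q^3-1\ne0\quad\text{in }K.$$
The left side is such a sum $\mu(F)$, so $\Psi\ne0$. By (3.3), $\Delta_j\Psi=0$ for
all $j$.

We now work in $\overline\PP=\PP/(X_{ji}^p)=S^{\otimes h}$, on which the $\Delta_j$
still act. Let $H$ be any monomial of degree $5(p-1)$ in each of
$X_0,\dots,X_{h-2}$ and of degree $3(p-1)$ in $X_{h-1}$. Then
$$\delta(H)=3q+2p^{h-1}-5\le4(q-1),$$
so $\Lambda(Q_{h-1}^{p-1}H)=0$ by (4.1). On the other hand, $\deg A\le2h(p-1)$ by
(3.3), and $Q_{h-1}^{p-1}H$ has degree $5(p-1)$ in every $X_j$. Thus, only the array
with all $c_{ji}=1$ contributes in (2.4i), and $-\Lambda(Q_{h-1}^{p-1}H)$ is the
coefficient of $\prod X_{ji}^{p-1}$ in $\Psi Q_{h-1}^{p-1}H$. Since $H$ is
arbitrary, $Q_{h-1}^{p-1}\Psi=0$ in $\overline\PP$. Applying a field automorphism
to $\OO$ produces another ovoid, and permutes the $X_j$ in $\Psi$ cyclically.
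Consequently,
$$Q_j^{p-1}\Psi=0\quad\text{in }\overline\PP,\text{ for every }j.$$

By (2.2), $\Delta_j(Q_j^r\Psi)=r(r+\half)Q_j^{r-1}\Psi$. The coefficient is nonzero
for $\half(p+1)\le r\le p-1$. Descending from $r=p-1$, we find that
$Q_j^{(p-1)/2}\Psi=0$ in $\overline\PP$. Now (2.3ii), applied in each tensor factor,
yields
$$\Psi=\Theta\prod_jQ_j^{k+2}\quad\text{in }\overline\PP$$
for some $\Theta$ of multidegree $(2k,\dots,2k)$. The stated formula follows, since
$F(\partial)$ annihilates each monomial of degree $\deg F$ that is not reduced.

Finally, $(k+2)+2k+\frac52=0$ in $K$, so (2.2) gives
$0=\Delta_j\Psi=(\Delta_j\Theta)\prod_iQ_i^{k+2}$ in $\overline\PP$. By (2.3ii),
multiplication by $Q^{k+2}$ is injective on $S_d$ for $d\le2k$. Thus
$\Delta_j\Theta=0$.
\end{proof}

\begin{lemma}
$\Theta[z]\ne0$ for some nonzero singular vector $z\in V$.
\end{lemma}

\begin{proof}
Let $\HH$ be the space of forms of degree $2k$ in seven variables annihilated by
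$\Delta$. It contains no nonzero multiple of $Q$. For, if $1\le b\le k$ and
$Q\nmid F$, the coefficient in (2.2) for a form $Q^bF$ of degree $2k$ is
$-b(b+\half)\ne0$. Since $2k<p$, the pairing $F(\partial)G$ is nondegenerate on
forms of degree $2k$, and $\HH$ is the annihilator of the multiples of $Q$. Hence
$\HH$ is isomorphic both to the degree $2k$ part of the coordinate ring of the
quadric and to its dual.

That degree $2k$ part is the induced module $H^0(2k\omega_1)$ for the algebraic
group of type $B_3$. It has a simple socle, which occurs just once as a composition
factor \cite[II.2]{Jantzen}; being self-dual, it is irreducible. Its highest weight
is $p$-restricted. By Steinberg's theorem \cite{Steinberg}, the tensor product of
the twists of $\HH$ by the $h$ automorphisms of $GF(q)$ is irreducible for
$\Omega(7,q)$.

This tensor product contains $\Theta$. Those of its members $\Theta'$ such that
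$\Theta'[z]=0$ for all nonzero singular $z\in V$ form a submodule. The submodule
does not contain $\prod_jB(t^{p^j},X_j)^{2k}$, for $t\ne0$ singular, so it is 0.
\end{proof}

\emph{Notation.} Fix $z$ as in (5.3), a singular vector $z'$ with $B(z,z')=1$, and
$U=\langle z,z'\rangle^\perp$. The formula in (5.2) is compatible with isometries.
After applying one to $\OO$, we may assume that $z$ and $z'$ have coordinates in
$GF(p)$. Write vectors as
$$s=xz'+yz+w\quad(w\in U),\qquad\text{so that}\qquad Q(s)=xy+Q(w).$$
Using a basis of $U$ defined over $GF(p)$, we replace each $X_j$ by corresponding
variables $x_j,y_j,w_j$. In an expression $F(\partial)Q^n$, where $F$ is a form in
$w$, the form $Q$ is now restricted to $U$. On this 5-space, (2.2) gives
$$\Delta Q^n=n(n+\tfrac32)Q^{n-1},\qquad\text{and}\qquad k=-\tfrac32\ \text{ in }K.$$
Let $T=\OO\cap z^\perp$, the set of points of $\OO$ at which $x=0$.

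\begin{lemma}
There are nonzero $c,c'\in K$ with the following properties, for forms $F_j$ in
$w$.

{\rm(i)} If $\deg F_j=d_j\le2p-2$, then $\mu\big(\prod x_j^{2p-2-d_j}F_j(w_j)\big)$
is $0$ if some $d_j\le p$, and is $c\prod F_j(\partial)Q^{k+2}$ if all $d_j=p+1$.

{\rm(ii)} If $\deg F_j=p-1-i_j$ and $G=\prod y_j^{i_j}F_j(w_j)$, then
$\sum_{s\in T}G[s]$ is $0$ if some $i_j\le1$, and is $c'\prod F_j(\partial)Q^k$ if
all $i_j=2$.
\end{lemma}

\begin{proof}
(i) The linear form $x=B(z,\cdot)$ acts in (5.2) as $\partial/\partial y$, and no
derivatives with respect to $x$ occur. We may therefore set all $x_j=0$ in
$\Theta\prod Q_j^{k+2}$. The result is $\Theta\prod Q(w_j)^{k+2}$, of degree at most
$2k=p-3$ in each $y_j$. The coefficient of $\prod y_j^{2k}$ in $\Theta$ is
$\Theta[z]$. Thus (i) holds with $c=((2k)!)^h\,\Theta[z]$.

(ii) We have $\mu(G)=0$ by (5.1), and $xy=-Q(w)$ on $\OO$. Hence
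$$\sum_{s\in T}G[s]=\mu(G)-\mu\Big(G\prod x_j^{p-1}\Big)
=-\mu\Big(\prod x_j^{p-1-i_j}(-Q(w_j))^{i_j}F_j(w_j)\Big).$$
Apply (i) with $d_j=p-1+i_j$, noting that $\Delta^2Q^{k+2}=-\half Q^k$ on $U$.
\end{proof}

\section{The cases $p=5$ and $7$}

Here the fact that no two points of $\OO$ are perpendicular gives a polynomial
identity that conflicts with (5.4i).

\begin{proposition}
$p\ne5,7$.
\end{proposition}

\begin{proof}
Suppose that $p=5$ or 7, so $k=1$ or 2. Each point of $\OO-T$ is spanned by a unique
vector $t=z'-Q(u)z+u$ with $u\in U$. Let $\Sigma$ be the set of these vectors $u$.
If $s=yz+w$ spans a point of $T$, then $B(s,t)=y+B(w,u)$ is nonzero. Consider the
polynomial
$$L(u_0,\dots,u_{h-1})=\sum_{s\in T}\prod_j\big(y^{p^j}+B(w^{p^j},u_j)\big)^{p-1}.$$
For $u\in\Sigma$ we have $L[u]=|T|=1$ in $K$, by (2.1). By (5.4ii), $L$ has degree
at most $2k$ in each $u_j$. Its component of multidegree $(2k,\dots,2k)$ is a
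nonzero multiple of $\prod Q(u_j)^k$, since differentiating $Q^k$ in the direction
$u$ a total of $2k$ times produces $(2k)!\,Q(u)^k$.

Choose a quartic form $G$ on $U$ with $G(\partial)Q^2\ne0$; this is possible since
$p>4$. Then
$$\sum_{u\in\Sigma}(L[u]-1)\prod_jG(u^{p^j})=0 .$$
Expand the summand into products of forms $F_j(u^{p^j})$, of degrees
$d_j\le2k+4=p+1$. Since $2p-2-d_j>0$, the sum of such a product over $\Sigma$ is the
number $\mu(\prod x_j^{2p-2-d_j}F_j(w_j))$ in (5.4i). All terms therefore vanish,
except for those arising from the top component of $L$. (The term $-1$ gives
$d_j=4\le p$.) It follows that
$$0=(GQ^k)(\partial)Q^{k+2}
=\Big(\prod_{n=3}^{k+2}n(n+\tfrac32)\Big)\,G(\partial)Q^2 .$$
However, $n+\frac32=n-k$ in $K$, and $k<n<p$ for each $n$ in the product. Thus no
factor is 0, a contradiction.
\end{proof}

\section{The case $p\ge11$; completion of the proof}

For larger $p$ we will show that (5.4ii) forces $T$ to have more than $q^2+1$
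points. The method is to bound from below the rank of a sum of $|T|$ bilinear forms
of small rank. We use a determinantal construction of the kind known as a Koszul
flattening (compare Landsberg and Ottaviani \cite{LO}).

Let $N=K[w]/(Q)$. Its component $N_d$ of degree $d$ has dimension
$$n_d=\tfrac16(d+1)(d+2)(2d+3).$$

\begin{lemma}
If $d\le k$, then $(F,F')\mapsto(FF')(\partial)Q^k$ defines a pairing
$N_d\times N_{2k-d}\to K$ with trivial left radical.
\end{lemma}

\begin{proof}
The pairing is well-defined since $\Delta Q^k=0$ on $U$. If $F$ has degree $d$ and
is not divisible by $Q$, then
$$F(\partial)Q^k\equiv k(k-1)\cdots(k-d+1)\,FQ^{k-d}\pmod{Q^{k-d+1}}.$$
Thus $F(\partial)Q^k$ is a nonzero form of degree $2k-d<p$, and some
$F'(\partial)$ does not annihilate it.
\end{proof}

\begin{proposition}
If $p\ge11$, then $|T|\ge\rho^h$, where $\rho=n_k+2n_{k-1}+n_{k-2}-n_{k-3}$.
\end{proposition}

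\begin{proof}
Choose a linear form $\ell$ and a quadratic form $f$ in $w$ that form a regular
sequence in $N$. Let $E$ be the space of triples $G=(G_1,G_2,G_3)$ of forms in $y$
and $w$, of degrees $k,k,k+1$ respectively. For $G,G'\in E$ set
$$\beta(G,G')=\det\begin{pmatrix}y&\ell&f\\G_1&G_2&G_3\\G'_1&G'_2&G'_3\end{pmatrix}.$$
This is a form of degree $2k+2=p-1$. Its value at any fixed vector is an alternating
bilinear form on $E$ that factors through $K^3$, and hence has rank at most 2.
Consequently, the bilinear form
$$\Gamma\Big(\bigotimes_jG^{(j)},\bigotimes_jG'^{(j)}\Big)
=\sum_{s\in T}\prod_j\beta(G^{(j)},G'^{(j)})(s^{p^j})$$
on $E^{\otimes h}$ has rank at most $2^h|T|$.

Grade $E$ by letting $E_i$, $i\ge-1$, consist of the triples
$(y^{i+1}F_1,\,y^iF_2,\,y^iF_3)$ in $E$ for which $F_1,F_2,F_3$ are forms in $w$
(with $F_2=F_3=0$ if $i=-1$). If $G\in E_i$ and $G'\in E_{i'}$, then $\beta(G,G')$ is
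$y^{i+i'+1}$ times a form in $w$. Define an alternating form $\Gamma_0$ on $E$ as
follows. It is 0 on $E_i\times E_{i'}$ unless $i+i'=1$; in that case, write
$\beta(G,G')=y^2F$ and set $\Gamma_0(G,G')=F(\partial)Q^k$.

Give $E^{\otimes h}$ the total grading. By (5.4ii), $\Gamma$ vanishes on each pair of
graded pieces whose degrees have sum less than $h$, and agrees with
$c'\Gamma_0^{\otimes h}$ when the sum is $h$. With the pieces suitably ordered, the
matrix of $\Gamma$ is therefore block triangular, and its diagonal blocks make up the
matrix of $c'\Gamma_0^{\otimes h}$. Thus
$$2^h|T|\ge\rank\Gamma\ge(\rank\Gamma_0)^h .$$

The rank of $\Gamma_0$ is twice the sum of its ranks on $E_{-1}\times E_2$ and on
$E_0\times E_1$. For the first of these, use
$$\beta\big((F,0,0),(0,y^2F_2,y^2F_3)\big)=y^2F\,(fF_2-\ell F_3),$$
where $F,F_2,F_3$ have degrees $k,k-2,k-1$. By (7.1), the rank is at least
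$$\dim(fN_{k-2}+\ell N_{k-1})=n_{k-2}+n_{k-1}-n_{k-3}.$$
For the second, use
$$\beta\big((0,F_2,F_3),(0,yF'_2,yF'_3)\big)=y^2(F_2F'_3-F_3F'_2),$$
where $F_2,F'_3$ have degree $k$, while $F_3,F'_2$ have degrees $k+1,k-1$. By (7.1),
the rank is at least $n_k+n_{k-1}$. Hence $\rank\Gamma_0\ge2\rho$, as required.
\end{proof}

\emph{Proof of Theorem I.} Ovoids exist if $p=3$ \cite{Kantor}, and do not exist if
$p=2$ \cite{Thas}. By (6.1), it remains to consider $p\ge11$, so that $k\ge4$. We
have $\rho=k^3+\half(7k^2+k)+2$ and $p^2=(2k+3)^2$, whence
$$\rho-p^2=k^3-\half(k^2+23k)-7 .$$
This equals 3 when $k=4$, and increases with $k$ from there on. Now (2.1) and (7.2)
produce the contradiction
$$q^2+1\ge|T|\ge(p^2+3)^h\ge q^2+3 .$$

\section{Corollaries}

In this section $q$ may be even or odd.

\emph{Proof of Theorem II.} (i) In the standard embedding of the hexagon, two points
are opposite if and only if they are not perpendicular \cite[Appendix]{CK}. By
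counting, $q^3+1$ pairwise nonperpendicular singular points meet every totally
singular plane. Thus the hexagon and the quadric have the same ovoids, as observed
by Thas \cite{Thas}. Apply Theorem I.

(ii) For $r=2$, elliptic quadrics are ovoids. For $r=3$ use Theorem I. For $r\ge4$
there are no ovoids, by \cite{Thas} when $q$ is even and by \cite{GM} when $q$ is
odd.

\smallskip
A \emph{perfect code} in a graph is a set $C$ of vertices such that every vertex is
at distance at most 1 from exactly one member of $C$. Generalized hexagons were
studied from this point of view by Cameron, Thas and Payne \cite{CTP}.

\begin{corollary}
The point graph of the $G_2(q)$ hexagon has a perfect code if and only if $q$ is a
power of $3$.
\end{corollary}

\begin{proof}
There are $(q^3+1)(q^2+q+1)$ points, and a ball of radius 1 has $q^2+q+1$ of them.
Two such balls are disjoint exactly when their centers are opposite. Thus the perfect
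codes are the ovoids.
\end{proof}

\begin{corollary}
If $q$ is not a power of $3$, then every ovoid of an $O^+(8,q)$ geometry spans the
underlying vector space.
\end{corollary}

\begin{proof}
The ovoid has $q^3+1$ points, of which a tangent hyperplane contains at most $q^2+1$.
If it lay in any other hyperplane, it would be an ovoid of an $O(7,q)$ geometry.
\end{proof}

A transitive group on a set $\Omega$ is \emph{separating} if, whenever $Y$ and $Z$
are subsets with $|Y|,|Z|>1$ and $|Y||Z|=|\Omega|$, some image of $Y$ is disjoint
from $Z$. A classical group acting on the points of its polar space is separating
exactly when that space has no ovoid, and separating groups are synchronizing
\cite{ACS}. This yields the following.

\begin{corollary}
$P\Omega(7,q)$ is separating on singular points if and only if $q$ is not a power of
$3$. In particular, it is synchronizing for all such $q$.
\end{corollary}

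\section{Concluding remarks}

1. Sections 2--5 apply when $p=3$. In that case $k=0$ and $\Theta$ is a nonzero
constant, so the sums in (5.2) are the same for an ovoid and for all of its images
under $O(7,q)$. The argument in Section 6 fails because the term $-1$ no longer has
degree small enough to be discarded. We have not classified the ovoids in
characteristic 3.

\smallskip
2. The modulus in Theorem III cannot be raised to $pq$ for any ovoid, since
$\Psi\ne0$ implies that $a\ne0$. For $m>1$ the function $a$ can vanish; it does so
for the $(q+1)$-ovoid formed by the singular points of an elliptic hyperplane.

\smallskip
3. The existence of ovoids of $O^+(8,q)$ for all $q$ is not decided here. Our proof
of (4.1) depends on knowing the intersection numbers of about half of all
hyperplanes, namely those of type $O^+(6,q)$, and there is no corresponding supply of
hyperplanes in even dimension.

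\end{document}
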